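\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Question}{Open problem}
\newcommand\n{\mathbf n}
\newcommand\e{\mathbf e}
\newcommand\ba{\mathbf a}
\newcommand\bb{\mathbf b}
\newcommand\Z{\mathbb Z}
\newcommand\bZ{\mathbf Z}
\newcommand\lr{\leftrightarrow}
\newcommand\ind{\mathbf 1}
\newcommand\cor[1]{\langle #1\rangle}

\title{Uniqueness of the incipient infinite cluster of the FK-Ising model and the susceptibility of the Ising model in dimensions three and four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We condition the FK-Ising model on $\Z^d$, $d\ge2$, to connect the origin to a distant set. As the set recedes and $\beta\to\beta_c$, the conditioned measure converges to a single limit, uniformly in the set and in the boundary conditions. In particular, the one-arm and supercritical constructions of the incipient infinite cluster exist and agree with the two-point construction of Panis. This answers two of his questions. The main tool is a version of Simon's inequality for reflected random currents.

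We then apply this result to the susceptibility of the nearest-neighbour Ising model. For $d\in\{3,4\}$ we prove that $(\beta_c-\beta)\chi(\beta)\to\infty$ as $\beta\nearrow\beta_c$. Thus, for $d\geq3$, the mean-field asymptotics of $\chi$ hold exactly when $d>4$.
\end{abstract}

\section{Introduction}

At a continuous percolation transition all clusters are finite. One nevertheless expects the cluster of the origin, conditioned to be large, to converge to an infinite object that does not depend on the conditioning: the \emph{incipient infinite cluster} (IIC). Kesten \cite{Kes} constructed it for planar Bernoulli percolation, both from the one-arm event at $p_c$ and from the infinite cluster as $p\searrow p_c$. His method extends to the planar FK-Ising model through crossing estimates. For high-dimensional Bernoulli percolation, constructions were given in \cite{HJ,HHH}. Chatterjee, Chinmay, Hanson and Sosoe \cite{CCHS} showed that there the limit is the same for a wide class of conditionings.

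For the FK-Ising model with $d\ge3$, Panis \cite{Pan} proved that $\phi_{\beta_c}[\,\cdot\mid0\lr x]$ converges as $|x|\to\infty$, and that a subcritical average of such measures has the same limit. He asked whether Kesten's two constructions give this limit too \cite[Open problems 1 and 2]{Pan}. His proof rests on the mixing property of random currents of Aizenman and Duminil-Copin \cite{ADC}. That property uses the regularity of $u\mapsto\cor{\sigma_u\sigma_x}$ given by reflection positivity, which is lost under general boundary conditions. One-arm probabilities have since been estimated in \cite{EGPS,Pei}, but to our knowledge both questions have remained open.

We first prove that all conditionings on a long connection, in all ferromagnetic environments, lead to the same IIC. We then use this uniformity to show that the susceptibility is not mean-field in dimensions three and four.

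\subsection{Definition of the model}

Let $|\cdot|$ be the sup norm and $\mathbb E$ the edge set of $\Z^d$. Put $\Lambda_n=\{|x|\le n\}$ and $\partial\Lambda_n=\{|x|=n\}$, and let $E_n$ be the set of edges with both endpoints in $\Lambda_n$. Constants $c,C>0$ depend only on $d$, unless a subscript indicates otherwise.

A \emph{network} is a finite multigraph $G=(V,E)$ with couplings $J_e\ge0$. Its Ising measure $\cor\cdot_G$ on $\{\pm1\}^V$ and its FK-Ising measure $\phi_G$ on $\{0,1\}^E$ have weights
\[
\exp\Big(\sum_{uv\in E}J_{uv}\sigma_u\sigma_v\Big)\qquad\text{and}\qquad 2^{k(\omega)}\prod_{e\in E}(e^{2J_e}-1)^{\omega_e},
\]
where $k(\omega)$ is the number of clusters. With $\sigma_S=\prod_{u\in S}\sigma_u$, the correlation $\cor{\sigma_S}_G$ is the $\phi_G$-probability that each cluster contains an even number of points of $S$. A boundary condition $\xi$ on a box is an identification of boundary vertices, and we write $\phi^\xi_{\Lambda_n,\beta}$ for the resulting measure with $J\equiv\beta$. The free ($\xi=0$) and wired ($\xi=1$) measures have the same infinite-volume limit $\phi_\beta$ \cite{Rao}. The magnetisation $m^*(\beta)=\cor{\sigma_0}^+_\beta=\phi_\beta[0\lr\infty]$ vanishes if and only if $\beta\le\beta_c$; see \cite{ADS} for $\beta=\beta_c$. We use Griffiths' inequalities and the standard monotonicity and Markov properties \cite{Gri} freely.

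We call $G$ an \emph{$(N,\delta)$-network} if it contains $(\Lambda_N,E_N)$, no other edge touches $\Lambda_{N-1}$, and $|J_e-\beta_c|\le\delta$ for all $e\in E_N$. Nothing is assumed about the rest of $G$. An \emph{$N$-network} is an $(N,0)$-network. A \emph{target} is a set $Y\subset V\setminus\Lambda_N$ with $\phi_G[0\lr Y]>0$. We say that a quantity converges \emph{uniformly over networks} if it converges as $N\to\infty$ and $\delta\to0$, uniformly in the network and the target.

\subsection{Uniqueness of the incipient infinite cluster}

\begin{Thm}\label{thm:main}
Let $d\ge2$. There is a probability measure $\phi^\infty$ on $\{0,1\}^{\mathbb E}$, with $\phi^\infty[0\lr\infty]=1$, that has the following property. For every local event $\mathcal A$ and every $\varepsilon>0$, there exist $N,\delta>0$ such that, for every $(N,\delta)$-network $G$ and every target $Y$,
\[
\big|\phi_G[\mathcal A\mid0\lr Y]-\phi^\infty[\mathcal A]\big|\le\varepsilon .
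\]
\end{Thm}

\begin{Cor}\label{cor:kesten}
Let $d\ge2$. Then $\phi_\beta[\,\cdot\mid0\lr Y]$ converges weakly to $\phi^\infty$ as $\beta\to\beta_c$ and $\operatorname{dist}(0,Y)\to\infty$, in any manner. Moreover, for any boundary conditions $\xi_n$,
\[
\phi^\infty=\lim_{n\to\infty}\phi_{\beta_c}[\,\cdot\mid0\lr\partial\Lambda_n]
=\lim_{n\to\infty}\phi^{\xi_n}_{\Lambda_n,\beta_c}[\,\cdot\mid0\lr\partial\Lambda_n]
=\lim_{\beta\searrow\beta_c}\phi_\beta[\,\cdot\mid0\lr\infty].
\]
\end{Cor}

The case $\beta=\beta_c$, $Y=\{x\}$ is \cite[Theorem 1.1]{Pan}, which our proof does not use. The first and third limits settle the two open problems above.

Theorem \ref{thm:main} comes from an intrinsic characterisation of $\phi^\infty$. Let $\omega\in\{0\lr\infty\}$. Form the network $G_n(\omega)$ from $(\Lambda_n,E_n)$, with $J\equiv\beta_c$, by identifying two vertices of $\partial\Lambda_n$ when they lie in the same cluster of $\omega|_{\mathbb E\setminus E_n}$, or both lie in infinite ones. Let $y_n(\omega)$ be the vertex that represents the infinite clusters. The kernel $\gamma_n$ keeps $\omega$ outside $E_n$ and resamples $E_n$ from $\phi_{G_n(\omega)}[\,\cdot\mid0\lr y_n(\omega)]$. Let $\mathcal G$ be the set of probability measures on $\{0\lr\infty\}$ that are invariant under every $\gamma_n$.

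\begin{Thm}\label{thm:gibbs}
Let $d\geq2$. Then $\mathcal G=\{\phi^\infty\}$. The measure $\phi^\infty$ is tail trivial, and it almost surely has exactly one infinite cluster, which is one-ended.
\end{Thm}

We also obtain ratio limit theorems.

\begin{Cor}\label{cor:ratio}
Let $d\geq2$. There are constants $\kappa(S)$, indexed by the finite sets $S\subset\Z^d$ of odd size, with $\kappa(\{u\})=1$ for all $u$, such that uniformly over networks
\[
\frac{\cor{\sigma_S\sigma_y}_G}{\cor{\sigma_0\sigma_y}_G}\to\kappa(S)\quad(\text{for targets }\{y\}),\qquad
\frac{\phi_G[u\lr Y]}{\phi_G[0\lr Y]}\to1 .
\]
In particular, $\cor{\sigma_S}^+_\beta/m^*(\beta)\to\kappa(S)$ as $\beta\searrow\beta_c$.
\end{Cor}

The proof has the shape of a Liouville theorem. To $\mu\in\mathcal G$ we attach a positive function $h$, a limit of averages of $\cor{\sigma_u\sigma_y}_G/\cor{\sigma_0\sigma_y}_G$. A reflection inequality bounds the gradient of $h$ by its averages at large scales, so these averages cannot tend to zero. A second moment argument then shows that no two elements of $\mathcal G$ are mutually singular, which forces uniqueness.

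Reflected currents were used in \cite{ADTW}, and Duminil-Copin and Panis \cite{DP} combined them with the Simon--Lieb quantity of a random set. The second moment argument adapts the switching step of \cite[Section 6]{ADC}.

\subsection{Susceptibility in dimensions three and four}

Let $\chi(\beta)=\sum_x\cor{\sigma_0\sigma_x}_\beta$. For $d>4$, Aizenman \cite{Aiz} proved that $(\beta_c-\beta)\chi(\beta)$ stays between two positive constants, and Panis \cite[Theorem 1.3]{Pan} proved that it converges. For $d=4$, Aizenman and Graham \cite{AG} bounded it above by $C|\log(\beta_c-\beta)|$. It is conjectured to grow like $|\log(\beta_c-\beta)|^{1/3}$, as it does for the weakly coupled $\varphi^4$ model \cite{BBS}. For the Ising model with $d\in\{3,4\}$, we know of no earlier lower bound better than a constant.

\begin{Thm}\label{thm:chi}
Let $d\in\{3,4\}$. As $\beta\nearrow\beta_c$, one has $\frac{\mathrm d}{\mathrm d\beta}\chi(\beta)^{-1}\to0$, and therefore
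\[
(\beta_c-\beta)\chi(\beta)\longrightarrow\infty .
\]
\end{Thm}

Together with \cite{Pan}, this shows that $\lim_{\beta\nearrow\beta_c}(\beta_c-\beta)\chi(\beta)$ exists in $(0,\infty]$ for all $d\ge3$, and is finite if and only if $d>4$.

\subsection{Open problems}

Our arguments are qualitative. They do not prove the conjectured logarithmic correction, and they leave the following questions open.

\begin{Question}
Find rates in Theorems \ref{thm:main} and \ref{thm:chi}.
\end{Question}

\begin{Question}
Does conditioning the cluster of $0$ to have at least $n$ vertices also give $\phi^\infty$ as $n\to\infty$?
\end{Question}

\section{The random current representation}

\subsection{Definition and main properties}

A \emph{current} on a network $G$ is a map $\n:E\to\{0,1,\dots\}$, with weight $w(\n)=\prod_eJ_e^{\n_e}/\n_e!$. Its set of \emph{sources} $\partial\n$ consists of the vertices of odd degree. An edge is open if $\n_e>0$. Put
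\[
\bZ^S_G[F]=\frac{\sum_{\partial\n=S}w(\n)F(\n)}{\sum_{\partial\n=\emptyset}w(\n)},\qquad\text{so that}\qquad\bZ_G^S[1]=\cor{\sigma_S}_G .
\]
Let $\mathbf P^S_G$ be the normalised measure, and write $uv$ for $\{u\}\Delta\{v\}$. Under the product $\bZ^{S,S'}=\bZ^S\otimes\bZ^{S'}$, connections and clusters $\mathbf C(\cdot)$ refer to $\n_1+\n_2$. A correlation in $G\setminus T$ is zero by convention if one of its points lies in $T$.

Given $\n_1+\n_2$, the weight of $(\n_1,\n_2)$ is proportional to the number of corresponding two-colourings of the multigraph $\n_1+\n_2$. Exchanging the colours along a path gives the \emph{switching principle} \cite[Lemma 2.1]{ADTW}. Namely, let $\mathcal E$ be an event for $\n_1+\n_2$ that forces an open path from $u$ to $v$ avoiding an edge set $E'$, and let $F$ depend on $\n_1|_{E'}$. Then
\begin{equation}\label{eq:switch}
\bZ^{S,S'}[F\ind_{\mathcal E}]=\bZ^{S\Delta uv,\,S'\Delta uv}[F\ind_{\mathcal E}].
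\end{equation}
On any network, we have
\begin{align}
\bZ^{ay,\emptyset}[u\in\mathbf C(a)]&=\cor{\sigma_a\sigma_u}\cor{\sigma_u\sigma_y},\label{eq:one}\\
\bZ^{ay,\emptyset}[u,v\in\mathbf C(a)]&\le\cor{\sigma_a\sigma_u}\cor{\sigma_u\sigma_v}\cor{\sigma_v\sigma_y}+\cor{\sigma_a\sigma_v}\cor{\sigma_v\sigma_u}\cor{\sigma_u\sigma_y}.\label{eq:two}
\end{align}
The first is a case of \eqref{eq:switch}. The second is \cite[Proposition A.3]{ADC}, and we recall its proof. Its left side equals $\bZ^{au,uy}[u\lr v]$. Let $X,X'\in[0,1]$ be the factors by which removing $\mathbf C(v)$ reduces $\cor{\sigma_a\sigma_u}$ and $\cor{\sigma_u\sigma_y}$. Conditioning on $\mathbf C(v)$ gives
\[
\mathbf P^{au,uy}[u\lr v]=\mathbf E^{\emptyset,\emptyset}[1-XX']\le\mathbf E^{\emptyset,\emptyset}[2-X-X']=\mathbf P^{au,\emptyset}[u\lr v]+\mathbf P^{\emptyset,uy}[u\lr v],
\]
and \eqref{eq:one} concludes.

The \emph{backbone} \cite{ABF} of a current with sources $xy$ is the following trail from $x$. At the current vertex, examine the unexamined incident edges in a fixed order, and cross the first one with odd current. Stop on reaching $y$. For a possible initial segment $\gamma$ ending at $v$, let $\bar\gamma$ be the set of examined edges. Let $\mathcal E_\gamma$ be the event that $\n$ is odd on $\gamma$ and even on $\bar\gamma\setminus\gamma$. On $\mathcal E_\gamma$, the rest of the current lives on $G\setminus\bar\gamma$ and has sources $vy$. Hence
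\begin{equation}\label{eq:chain}
\bZ^{xy}[\mathcal E_\gamma]=\bZ^{xv}[\mathcal E_\gamma]\,\cor{\sigma_v\sigma_y}_{G\setminus\bar\gamma}\le\bZ^{xv}[\mathcal E_\gamma]\,\cor{\sigma_v\sigma_y}_G .
\end{equation}
If neither of $\gamma,\gamma'$ extends the other, then $\mathcal E_\gamma$ and $\mathcal E_{\gamma'}$ are disjoint. In particular, the backbone visits $v$ with $\bZ^{xy}$-weight at most $\cor{\sigma_x\sigma_v}\cor{\sigma_v\sigma_y}$.

\subsection{Coupling with the FK-Ising model}

\begin{Prop}[{\cite{LW}, \cite[Theorem 3.2]{ADTW}}]\label{prop:coupling}
Sample $\n$ from $\mathbf P^{uv}_G$, and open in addition each edge $e$ independently with probability $1-e^{-J_e}$. The resulting configuration has law $\phi_G[\,\cdot\mid u\lr v]$.
\end{Prop}

Set $\vartheta(n,M)=\phi^1_{\Lambda_M,\beta_c}[\Lambda_n\lr\partial\Lambda_M]$. Since $m^*(\beta_c)=0$, this tends to $0$ as $M\to\infty$. If $G'$ is obtained from an $M$-network by lowering couplings or deleting edges, then for all $u,v$,
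\begin{equation}\label{eq:theta}
\bZ^{uv}_{G'}[\Lambda_n\lr\partial\Lambda_M]\le\phi_{G'}[\Lambda_n\lr\partial\Lambda_M]\le\vartheta(n,M).
\end{equation}
For an $(N,\delta)$-network and $M\le N$, the restriction of $\phi_G$ to $E_M$ lies between $\phi^0_{\Lambda_M,\beta_c-\delta}$ and $\phi^1_{\Lambda_M,\beta_c+\delta}$. Also, $\{u\lr v\}$ differs from a local event only if $u$ is connected far away. Thus, for every local event $\mathcal A$,
\begin{equation}\label{eq:local}
\phi_G[\mathcal A,\,u\lr v]\to\phi_{\beta_c}[\mathcal A,\,u\lr v]\quad\text{uniformly over networks.}
\end{equation}

\subsection{The critical two-point function}

Write $\tau(u,v)=\tau(v-u)=\cor{\sigma_u\sigma_v}_{\beta_c}$, $g(r)=\tau(r\e_1)$ and $\chi_R=\sum_{x\in\Lambda_R}\tau(x)$. The function $g$ decreases to $0$. The Messager--Miracle-Sol\'e (MMS) inequalities \cite{MMS}, Simon's bound \cite{Sim} and the infrared bound \cite{FSS} give
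\begin{equation}\label{eq:mms}
g(|x|_1)\le\tau(x)\le g(|x|),\qquad cr^{1-d}\le g(r)\le Cr^{2-d},
\end{equation}
the last bound being trivial for $d=2$. It follows that
\begin{equation}\label{eq:chiR}
\chi_R\ge cR^dg(R),\qquad\chi_R\to\infty,\qquad\chi_{R+1}\le(1+C/R)\chi_R,\qquad\chi_{2R}\le C\chi_R .
\end{equation}
We also need the gradient estimate (compare \cite[Proposition 5.9]{ADC})
\begin{equation}\label{eq:grad}
|\tau(z+\e_i)-\tau(z)|\le C|z|^{1-d}\qquad(z\ne0).
\end{equation}
To prove it, recall the spectral representation \cite[Proposition 5.3]{ADC}. For $\beta<\beta_c$ and finitely supported $v:\Z^{d-1}\to\mathbb C$, the sum $\sum_{a,b}v_a\bar v_b\cor{\sigma_{(0,a)}\sigma_{(r,b)}}_\beta$ is a positive mixture of non-increasing exponentials in $r\geq1$. Letting $\beta\nearrow\beta_c$, we see that $g$ is convex and that $a\mapsto\tau((r,a))-\tau((r+1,a))$ is positive semidefinite. The latter function is therefore bounded by its value at $0$, which is
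\[
g(r)-g(r+1)\le\tfrac2rg(\lceil r/2\rceil)\le Cr^{1-d}.
\]
By symmetry we may take $z$ with nonnegative coordinates. The above proves \eqref{eq:grad} if $z_i=|z|$. If $z_i<z_j=|z|$, the MMS inequalities give $\tau(z)\ge\tau(z+\e_i)\ge\tau(z+\e_j)$, which reduces to the previous case.

\section{The incipient infinite cluster}

The theorems follow from two propositions. We extend configurations on $E_N$ by zero to $\mathbb E$.

\begin{Prop}\label{prop:limit}
Let $\mu_k=\phi_{G_k}[\,\cdot\mid0\lr Y_k]$, where $G_k$ is an $(N_k,\delta_k)$-network, $N_k\to\infty$ and $\delta_k\to0$. Every weak limit point $\mu$ of $(\mu_k)$ belongs to $\mathcal G$, and almost surely has a single, one-ended, infinite cluster.
\end{Prop}

\begin{Prop}\label{prop:common}
There is a probability measure $\psi$ that is absolutely continuous with respect to every $\mu\in\mathcal G$.
\end{Prop}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:gibbs}]
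By compactness and Proposition \ref{prop:limit}, $\mathcal G$ is not empty. Suppose that $\mu\ne\mu'$ belong to $\mathcal G$, and let $\lambda=\mu-\mu'=\lambda^+-\lambda^-$ be the Jordan decomposition. The positive measure $\lambda^+\gamma_n$ dominates $\lambda\gamma_n=\lambda$, so it dominates $\lambda^+$. The two have the same mass, so $\lambda^+\gamma_n=\lambda^+$, and likewise for $\lambda^-$. After normalisation, $\lambda^+$ and $\lambda^-$ are mutually singular elements of $\mathcal G$. This contradicts Proposition \ref{prop:common}.

Hence $\mathcal G$ has one element, which we call $\phi^\infty$. By Proposition \ref{prop:limit}, every sequence $(\mu_k)$ as above converges to it, and this is Theorem \ref{thm:main}. Conditioning $\phi^\infty$ on a tail event of positive probability gives an element of $\mathcal G$, so $\phi^\infty$ is tail trivial.
\end{proof}

\subsection{Limit points: proof of Proposition \ref{prop:limit}}

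Fix $n+1<M$ and put $\mathbb A=E_M\setminus E_n$. Call a cluster of $\omega|_{\mathbb A}$ \emph{crossing} if it meets both $\partial\Lambda_n$ and $\partial\Lambda_M$. Let $\mathcal O_M$ be the event that there is exactly one crossing cluster.

\begin{Lem}\label{lem:onearm}
One has $\limsup_k\mu_k[\mathcal O_M^c]\le C_n\vartheta(n,M)$.
\end{Lem}

\begin{proof}
Work under $\phi_{G_k}$, and reveal all edges outside $E_M$. Then repeat the following step. Choose a vertex of $\partial\Lambda_M$ that is joined to $Y_k$ by revealed open edges and whose cluster in $\mathbb A$ is unexplored, and reveal all edges of $\mathbb A$ touching this cluster. Stop when a crossing cluster is found or when no such vertex remains. A crossing cluster is found exactly when $Y_k\lr\Lambda_n$.

In that case, any other crossing cluster consists of unrevealed edges. Given also the edges of $E_n$, the unrevealed edges follow an FK-Ising measure on a subgraph of $\mathbb A$ in which only vertices of $\partial\Lambda_n\cup\partial\Lambda_M$ are identified. This measure is dominated by the measure on $\mathbb A$ at parameter $\beta_c+\delta_k$ with all these vertices wired together. At $\beta_c$, the latter gives probability at most $C_n\vartheta(n,M)$ to a crossing, by finite energy in $E_n$. So, for large $k$,
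\[
\phi_{G_k}[\mathcal O_M^c,\,0\lr Y_k]\le C_n\vartheta(n,M)\,\phi_{G_k}[\Lambda_n\lr Y_k].
\]
Opening $E_n$ shows that $\phi_{G_k}[\Lambda_n\lr Y_k]\le C_n\phi_{G_k}[0\lr Y_k]$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:limit}]
Clearly $\mu[0\lr\infty]=1$. The event $\mathcal O_M$ is local, so $\mu[\mathcal O_M]\to1$ as $M\to\infty$, for every $n$. This excludes a second infinite cluster and a second end.

On $\mathcal O_M$, the non-crossing clusters that meet $\partial\Lambda_n$ are entire clusters of the configuration outside $E_n$, and only the crossing one can lead to $Y_k$ or to infinity. Therefore, on $\mathcal O_M$, the conditional law of $E_n$ under $\mu_k$ given all other edges depends only on $\omega|_{\mathbb A}$ and on the couplings in $E_n$. It converges to $\gamma_n$ as $k\to\infty$. For a local function $F$, passing to the limit gives
\[
|\mu[F]-\mu[\gamma_nF]|\le2\|F\|_\infty\,\mu[\mathcal O_M^c].
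\]
Let $M\to\infty$.
\end{proof}

\subsection{Uniqueness: proof of Proposition \ref{prop:common}}

The key estimate is the following. We prove it in Section \ref{sec:reflection}.

\begin{Prop}[Reflected Simon inequality]\label{prop:reflect}
For every $k\ge2$ and $\varepsilon>0$ there exists $N$ such that, for every $N$-network $G$ and every $y\notin\Lambda_N$, the function $f(u)=\cor{\sigma_u\sigma_y}_G$ satisfies
\[
f(\e_1)-f(-\e_1)\le\sum_{z\in\partial\Lambda_k}|\tau(z-\e_1)-\tau(z+\e_1)|\,f(z)+\varepsilon f(0).
\]
\end{Prop}

A translate of an $N$-network by $a$ is an $(N-|a|)$-network, so the inequality applies around any point and in any coordinate direction.

Fix $\mu\in\mathcal G$. On $E_N$, it is a mixture of measures $\phi_G[\,\cdot\mid0\lr y]$, where $G=G_N(\omega)$ is an $(N-1)$-network and $y=y_N(\omega)$. Let $h_N(u)$ be the average of $f(u)/f(0)$ under this mixture. Griffiths' inequality gives $c_u\le f(u)/f(0)\le C_u$. Along a subsequence, $h_N$ therefore converges pointwise to some $h:\Z^d\to(0,\infty)$. An inequality that is linear in finitely many values of $f$ passes to $h$, with its coefficients replaced by their limits from \eqref{eq:local}. Put
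\[
W_R=\Lambda_{4R}\setminus\Lambda_R,\qquad\bar h_R=R^{-d}\sum_{u\in W_R}h(u).
\]

\paragraph{Step 1: $\liminf_R\bar h_R>0$.}
By Proposition \ref{prop:reflect} and \eqref{eq:grad},
\[
|h(a+\e_i)-h(a-\e_i)|\le Ck^{1-d}\sum_{z\in a+\partial\Lambda_k}h(z).
\]
For $R>|a|$, averaging over $k\in[2R,3R]$ bounds the left side by $C\bar h_R$. If $\liminf\bar h_R=0$, then $h$ is $2\Z^d$-periodic. But then $\bar h_R\ge c\,h(0)$ for all large $R$, a contradiction.

\paragraph{Step 2: $\inf h>0$.}
By \eqref{eq:mms}, $s^{d-1/2}g(s)\to\infty$. So there are infinitely many $r$ such that $s^{d-1/2}g(s)\le r^{d-1/2}g(r)$ for all $1\le s\le r$. For such a large $r$, call $R=\lfloor r/(8d)\rfloor$ a \emph{good scale}. By \eqref{eq:mms}, for $|a|\le R/2$ and $u,v\in W_R$,
\begin{equation}\label{eq:good}
g(r)\le\tau(a,u)\le Cg(r),\qquad\sum_{u'\in W_R}\tau(u',v)\le\chi_r\le CR^dg(r).
\end{equation}
Take weights $t_u\ge0$, and set $U=\sum_{u\in W_R}t_u\ind[u\lr y]$ under $\bZ_G^{ay,\emptyset}$. Any $F$ with values in $[0,1]$ satisfies
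\begin{equation}\label{eq:quad}
F\ge2FU-U^2 .
\end{equation}
Integrate this with $F=1$, use \eqref{eq:one} and \eqref{eq:two}, and pass to $h$. We get
\[
h(a)\ge2\sum_ut_u\tau(a,u)h(u)-2\sum_{u,v}t_ut_v\tau(a,u)\tau(u,v)h(v).
\]
Choose $t_u=c/(R^dg(r))$ with $c$ small. Then \eqref{eq:good} gives $h(a)\ge c\bar h_R$ for every good scale $R\ge2|a|$. By Step 1, $h_{\min}:=\inf h>0$.

\paragraph{Step 3: conclusion.}
Put $\Sigma_R=\sum_{u\in W_R}\tau(u)$ and
\[
\psi_R=\Sigma_R^{-1}\sum_{u\in W_R}\phi_{\beta_c}[\,\cdot\,,\,0\lr u].
\]
Let $\psi$ be a weak limit of these probability measures along a sequence of good scales. It does not depend on $\mu$.

Let $\mathcal A$ depend on the edges of $E_n$. Let $F(\n_1)$ be the conditional probability of $\mathcal A$ after the sprinkling of Proposition \ref{prop:coupling}. It depends only on $\n_1|_{E_n}$, and $\bZ^{0u}_G[F]=\phi_G[\mathcal A,0\lr u]$ for every vertex $u$. Let $\mathcal E_u$ be the event that $u$ is connected to $y$ in $\n_1+\n_2$ without using $E_n$. By \eqref{eq:switch}, for $u\in W_R$ and $R>n$,
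\begin{align*}
\bZ^{0y,\emptyset}[F\ind[u\lr y]]&\ge\bZ^{0y,\emptyset}[F\ind_{\mathcal E_u}]=\bZ^{0u,uy}[F\ind_{\mathcal E_u}]\\
&\ge\phi_G[\mathcal A,0\lr u]\,f(u)-\cor{\sigma_0\sigma_u}_G\sum_{v\in\Lambda_n}\cor{\sigma_u\sigma_v}_Gf(v).
\end{align*}
The last inequality holds because $\mathcal E_u$ occurs unless the backbone of $\n_2$ visits $\Lambda_n$.

Now integrate \eqref{eq:quad} with $a=0$ and $t_u=t/(\Sigma_Rh(u))$, divide by $f(0)$, average over the mixture, and pass to the limit. By \eqref{eq:two} and \eqref{eq:good},
\[
\mu[\mathcal A]\ge2t\,\psi_R[\mathcal A]-\frac{2t}{h_{\min}}\max_{u\in W_R}\sum_{v\in\Lambda_n}\tau(u,v)h(v)-\frac{Ct^2}{h_{\min}} .
\]
The middle term tends to $0$ as $R\to\infty$. Optimising over $t\geq0$ gives
\[
\mu[\mathcal A]\ge c\,h_{\min}\,\psi[\mathcal A]^2 .
\]
The constant does not depend on $n$. The inequality extends to all measurable $\mathcal A$ by approximation in $\mu+\psi$, so $\psi\ll\mu$.\qed

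\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{cor:kesten}]
A box $\Lambda_{N+1}$ with any boundary condition is an $(N,|\beta-\beta_c|)$-network. Let $Y$ be a set disjoint from $\Lambda_{N+1}$, or $Y=\infty$. Conditioning on the edges outside $E_{N+1}$ writes $\phi_\beta[\,\cdot\mid0\lr Y]$ as a mixture of conditioned measures on such networks. The target is the set of boundary vertices joined to $Y$ from outside. Apply Theorem \ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ratio}]
Let $\mathcal B$ be either $\{u\lr Y\}$, in which case we put $S=\{u\}$, or the event whose probability is $\cor{\sigma_S\sigma_y}_G$, in which case $Y=\{y\}$. Take $n$ with $S\subset\Lambda_{n-1}$. Let $\rho$ be the ratio of the conditional probabilities of $\mathcal B$ and of $\{0\lr Y\}$, given the edges outside $E_n$. The first vanishes whenever the second does, and $\rho\le C_n$ otherwise. Hence
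\[
\phi_G[\mathcal B]/\phi_G[0\lr Y]=\phi_G[\rho\mid0\lr Y].
\]
On $\mathcal O_M$, the function $\rho$ is local and converges to $\cor{\sigma_S\sigma_{y_n}}_{G_n}/\cor{\sigma_0\sigma_{y_n}}_{G_n}$ as $\delta\to0$. By Lemma \ref{lem:onearm} and Theorem \ref{thm:main}, the left side converges to the $\phi^\infty$-expectation of this ratio, which we call $\kappa(S)$.

Translating networks gives $\kappa(\{u+v\})=\kappa(\{u\})\kappa(\{v\})$, and reflecting them gives $\kappa(\{-u\})=\kappa(\{u\})$. Hence $\kappa(\{u\})=1$. For the last assertion, take $G$ to be a large wired box with boundary vertex $y$.
\end{proof}

\section{The susceptibility when $d\in\{3,4\}$: proof of Theorem \ref{thm:chi}}

\subsection{Reduction to two lemmas}

Let $U_4\le0$ be Ursell's four-point function, and set
\begin{align}
D(ax,by)&=\cor{\sigma_a\sigma_x}\cor{\sigma_b\sigma_y}+\tfrac12U_4(a,x,b,y),\label{eq:D}\\
U_4(a,x,b,y)&=\cor{\sigma_a\sigma_x\sigma_b\sigma_y}-\cor{\sigma_a\sigma_x}\cor{\sigma_b\sigma_y}-\cor{\sigma_a\sigma_b}\cor{\sigma_x\sigma_y}-\cor{\sigma_a\sigma_y}\cor{\sigma_x\sigma_b}.\notag
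\end{align}
Aizenman \cite{Aiz} showed that $D(ax,by)=\bZ^{ax,by}[a\not\lr b]$, and that for $\beta<\beta_c$
\begin{equation}\label{eq:deriv}
-\frac{\mathrm d\chi^{-1}}{\mathrm d\beta}=2d\,p_\beta(0,\e_1),\qquad\text{where}\quad p_\beta(a,b)=\frac1{\chi(\beta)^2}\sum_{x,y}D_\beta(ax,by)\in[0,1];
\end{equation}
see \cite[Section 4.1]{Pan}. We must prove that $p_\beta(0,\e_1)\to0$. With $U_4$ evaluated at $\beta_c$, define
\[
I_R(a,b)=\frac1{2\chi_R^2}\sum_{\substack{x\in a+\Lambda_R\\y\in b+\Lambda_R}}|U_4(a,x,b,y)|,\qquad
V_L(R)=\sum_{\substack{x_1,\dots,x_4\in\Lambda_{3R}\\|x_i-x_j|>L\ (i\neq j)}}|U_4(x_1,\dots,x_4)| .
\]
Thus $I_R(a,b)$ is the probability that currents from $a$ and $b$, with endpoints averaged at scale $R$, intersect. The first lemma says that avoidance with positive probability improves to avoidance with probability close to one. The second turns this into a lower bound on $|U_4|$.

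\begin{Lem}\label{lem:boost}
Suppose that $\limsup_{\beta\nearrow\beta_c}p_\beta(0,\e_1)>0$. Then:
\begin{enumerate}
\item[(i)] there exist $u_1,\dots,u_4$ such that $\limsup_R\sum_{i<j}I_R(u_i,u_j)\le\frac12$;
\item[(ii)] for every $\varepsilon>0$ there exist $a,b$ such that $\limsup_R\chi_R^{-1}\sum_{x\in a+\Lambda_R}\tau(a,x)I_R(x,b)\le\varepsilon$.
\end{enumerate}
\end{Lem}

\begin{Lem}\label{lem:surgery}
If (i) holds, there is $c_0>0$ such that, for every $L\geq1$, one has $V_L(R)\ge c_0R^d\chi_R^4$ for all large $R$.
\end{Lem}

We use the following published results at $\beta_c$. Put $B_L=\sum_{x\in\Lambda_L}\tau(x)^2$. For $d=4$, the improved tree diagram bound \cite[Theorem 1.3]{ADC} states that, for points at mutual distance larger than $L$,
\begin{equation}\label{eq:tree}
|U_4(x_1,\dots,x_4)|\le CB_L^{-c}\sum_u\prod_{i=1}^4\tau(u,x_i).
\end{equation}
By \cite[Theorems 1.8 and 1.3]{DP}, $B_L\to\infty$ for $d\in\{3,4\}$, and for all large $n$,
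\begin{equation}\label{eq:DP}
g(n)\ge c\Big(\chi_{4n}+n^{d-2}\sum_{k=0}^{4n}(k+2)g(k)\Big)^{-1}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:chi}]
Suppose that $p_\beta(0,\e_1)$ does not tend to $0$, so that both lemmas apply.

\emph{The case $d=4$.} Since $s^{3/2}g(s)\to0$, there are infinitely many $R$ with $s^{3/2}g(s)\le R^{3/2}g(R)$ for all $s\ge R$. For these $R$ and every $u$, \eqref{eq:mms} and \eqref{eq:chiR} give
\[
\sum_{x\in\Lambda_{3R}}\tau(u,x)\le C\chi_R\,(1+|u|/R)^{-3/2}.
\]
By \eqref{eq:tree}, $V_L(R)\le CB_L^{-c}R^4\chi_R^4$. For large $L$ this contradicts Lemma \ref{lem:surgery}.

\emph{The case $d=3$.} Here constants may depend on $c_0$. Since $D\ge0$, we have $V_1(R)\le CR^6\chi_R^2$. Lemma \ref{lem:surgery} gives $\chi_R\le CR^{3/2}$, and so $g(R)\le CR^{-3/2}$. Then \eqref{eq:DP} gives $g(R)\ge cR^{-3/2}$. It follows that $\chi_R\ge cR^{3/2}$, and that $\tau\ge c\chi_R/R^3$ on $\Lambda_R$.

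Take $a,b$ as in Lemma \ref{lem:boost}(ii). Translating $x_3$ to $b$ in the definition of $V_1(R)$, we get for large $R$
\[
V_1(R)\le2|\Lambda_{3R}|\,\chi_{7R}^2\sum_{x\in a+\Lambda_{7R}}I_{7R}(x,b)\le C\varepsilon R^6\chi_R^2\le C\varepsilon R^3\chi_R^4 .
\]
For small $\varepsilon$ this contradicts Lemma \ref{lem:surgery}.

So $p_\beta(0,\e_1)\to0$ in both cases. Integrating \eqref{eq:deriv} from $\beta$ to $\beta_c$, where $\chi^{-1}$ vanishes, gives $\chi(\beta)^{-1}=o(\beta_c-\beta)$.
\end{proof}

\subsection{Proof of Lemma \ref{lem:boost}}

Choose $\beta_k\nearrow\beta_c$ such that $p_{\beta_k}(a,b)$ converges for all $a,b$, to a limit $p(a,b)$ with $p^*:=\sup p>0$. The function $p$ is translation invariant. Currents below are at parameter $\beta_k$, and we omit $k$ from the notation. The symbols $\tau$ and $\chi_R$ keep their critical meaning.

For finite $T\subset\Z^d$, let $\tau_T\le\tau$ be the two-point function at $\beta_k$ on $\Z^d\setminus T$. Define
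\[
h_T(a)=\frac1{\chi(\beta_k)}\sum_x\tau_T(a,x)\le1,\qquad
\nu_a^T(T')=\frac1{\chi(\beta_k)}\sum_x\bZ^{ax,\emptyset}_{\Z^d\setminus T}[\mathbf C(a)=T'].
\]
Infinite-volume quantities are limits from finite boxes. No mass is lost in these limits, because \eqref{eq:one} bounds the expected cluster size when $\beta_k<\beta_c$. The measure $\nu_a^T$ has mass $h_T(a)$, so $\nu_a:=\nu_a^\emptyset$ is a probability measure. By \eqref{eq:one},
\begin{equation}\label{eq:nu}
\nu_a^T[u\in T']=\tau_T(a,u)h_T(u).
\end{equation}
Conditioning on the two clusters in either order gives
\begin{equation}\label{eq:sym}
\bZ^{ax,\emptyset}[\mathbf C(a)=T]\;\bZ^{by,\emptyset}_{\Z^d\setminus T}[\mathbf C(b)=T']
=\bZ^{by,\emptyset}[\mathbf C(b)=T']\;\bZ^{ax,\emptyset}_{\Z^d\setminus T'}[\mathbf C(a)=T],
\end{equation}
and the sum of this over $T,T'$ is $D(ax,by)$. Therefore
\[
Q_{ab}(T,T'):=\nu_a(T)\nu_b^T(T')=\nu_b(T')\nu_a^{T'}(T)
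\]
has mass $p_{\beta_k}(a,b)$, and its second marginal is at most $\nu_b$.

\paragraph{Step 1: moving a source far away.}
Let $U_R(T')=|T'\cap(b+\Lambda_R)|/\chi_R$. Then $\nu_b[U_R]\to1$ as $k\to\infty$, and by \eqref{eq:two},
\begin{equation}\label{eq:UU}
\nu_b[U_RU_{R'}]\le\frac1{\chi_R\chi_{R'}}\sum_{u\in\Lambda_R,\,v\in\Lambda_{R'}}\big(\tau(u)+\tau(v)\big)\tau(u,v).
\end{equation}
By \eqref{eq:chiR}, the right side is at most $C$ when $R=R'$, and at most $1+o(1)$ when $R$ is fixed and $R'\to\infty$. Let $U$ be the average of the $U_R$ over many well-separated radii, taken from any prescribed infinite set. Then $\limsup_k\nu_b[(U-1)^2]$ is as small as we like.

Let $F=F(T)$ take values in $[0,1]$; it may depend on $k$. We have $Q_{ab}[F]\le Q_{ab}[FU]+\nu_b[|U-1|]$. By \eqref{eq:nu},
\[
Q_{ab}[FU_R]=\chi_R^{-1}\sum_{y\in b+\Lambda_R}Q_{ay}[F\,\tau_T(b,y)].
\]
Choosing the radii along a sequence that realises the lower limit below, we obtain
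\begin{equation}\label{eq:push}
\limsup_kQ_{ab}[F]\le\liminf_{R\to\infty}\chi_R^{-1}\sum_{y\in b+\Lambda_R}\limsup_kQ_{ay}[F\,\tau_T(b,y)].
\end{equation}
With $F=1$, this gives $p(a,b)\le\liminf_R\chi_R^{-1}\sum_{y\in b+\Lambda_R}\tau(b,y)p(a,y)$. The right side does not depend on $b$, by \eqref{eq:chiR} and because $\tau(b,y)/\tau(y)\to1$ as $|y|\to\infty$ (Corollary \ref{cor:ratio}). Taking the supremum over $b$, we find that
\begin{equation}\label{eq:dense}
\lim_{R\to\infty}\chi_R^{-1}\sum_{y\in\Lambda_R}\tau(y)\big(p^*-p(a,y)\big)=0\qquad\text{for every }a.
\end{equation}

\paragraph{Step 2: decoupling.}
Fix $a,b,y\in\Lambda_n$. By \eqref{eq:D}, \eqref{eq:local} and Corollary \ref{cor:ratio}, the ratio $D_G(ax,by)/\cor{\sigma_a\sigma_x}_G$ converges uniformly over networks with target $\{x\}$. Call the limit $\ell(a;b,y)$; it lies in $[0,\tau(b,y)]$. Apply this in $\Z^d\setminus T'$, where $T'\cap\Lambda_M=\emptyset$. The terms with $x\in\Lambda_M$ are negligible since $\chi(\beta_k)\to\infty$. We get
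\begin{equation}\label{eq:ell}
\nu_a^{T'}[\tau_{T\cup T'}(b,y)]=\frac1{\chi(\beta_k)}\sum_xD_{\Z^d\setminus T'}(ax,by)=\ell(a;b,y)\,h_{T'}(a)+o(1),
\end{equation}
where $o(1)\to0$ uniformly in $T'$ as $k\to\infty$ and then $M\to\infty$. For such $T'$ we also have
\[
\tau_T(b,y)\le\tau_{T\cup T'}(b,y)+\vartheta(n,M).
\]
Indeed, the FK probability that the cluster of $b$ is a given subset of $\Lambda_{M-1}$ increases when $T'$ is removed, and \eqref{eq:theta} bounds the probability of all other clusters.

By \eqref{eq:nu}, $\nu_z[T'\cap\Lambda_M\neq\emptyset]\le\sum_{v\in\Lambda_M}\tau(z,v)$. Combining these three estimates gives, for every $z$,
\[
Q_{az}[\tau_T(b,y)]\le\ell(a;b,y)\,p_{\beta_k}(a,z)+\sum_{v\in\Lambda_M}\tau(z,v)+\vartheta(n,M)+o(1).
\]
Let $k$, $|z|$ and $M$ tend to infinity, in this order. Now use \eqref{eq:push} with $y$ in place of $b$ and with $F=\tau_T(b,y)$, bounding $\tau_T(y,z)$ by $\tau(y,z)$. Since $\chi_R\to\infty$, only large $z$ contribute, and so
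\[
\limsup_kQ_{ay}[\tau_T(b,y)]\le p^*\ell(a;b,y).
\]
Inserting this in \eqref{eq:push} with $F=1$ yields
\begin{equation}\label{eq:boost}
\liminf_{R\to\infty}\ell_R(a,b)\ge\frac{p(a,b)}{p^*},\qquad\text{where}\quad\ell_R(a,b)=\chi_R^{-1}\sum_{y\in b+\Lambda_R}\ell(a;b,y)\le1 .
\end{equation}

\paragraph{Step 3: conclusion.}
Let $\Phi(T)=\chi_R^{-1}\sum_{y\in b+\Lambda_R}\tau_T(b,y)\in[0,1]$. By \eqref{eq:ell} with $T'=\emptyset$, we have $\nu_x[\Phi]\to\ell_R(x,b)$ for every $x$. Apply the Cauchy--Schwarz inequality to $U_R(1-\Phi)$, with $U_R$ now centred at $a$, and use \eqref{eq:UU}. This gives
\[
\liminf_k\chi_R^{-1}\sum_{x\in a+\Lambda_R}\nu_a[\ind_{x\in T}\,\Phi]\ge1-C\big(1-\ell_R(a,b)\big)^{1/2}.
\]
On the other hand, by \eqref{eq:sym} and \eqref{eq:nu},
\[
\nu_a[\ind_{x\in T}\,\tau_T(b,y)]=\sum_{T'}\bZ^{by,\emptyset}[\mathbf C(b)=T']\,\tau_{T'}(a,x)\,h_{T'}(x).
\]
Since $h_{T'}\le1$, this is at most $D(ax,by)$. Since $\tau_{T'}\le\tau$, it is also at most $\tau(a,x)\,\nu_x[\tau_T(b,y)]$. Letting $k\to\infty$, the two bounds give, for all $a,b,R$,
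\begin{gather*}
I_R(a,b)\le C\big(1-\ell_R(a,b)\big)^{1/2},\\
\chi_R^{-1}\sum_{x\in a+\Lambda_R}\tau(a,x)\big(1-\ell_R(x,b)\big)\le C\big(1-\ell_R(a,b)\big)^{1/2}.
\end{gather*}
By \eqref{eq:dense}, we may choose $u_1,\dots,u_4$ one after another so that all $p(u_i,u_j)$, $i<j$, are as close to $p^*$ as we like. The first inequality and \eqref{eq:boost} then give (i). By both inequalities and Jensen's inequality, the average in (ii) is at most $C(1-\ell_R(a,b))^{1/4}$. Choosing $p(a,b)$ close to $p^*$ gives (ii).\qed

\subsection{Proof of Lemma \ref{lem:surgery}}

We first work at $\beta_c$ in a finite box. For pairs $\ba_i=a_ix_i$, write $\cor{\ba_i}=\cor{\sigma_{a_i}\sigma_{x_i}}$. Let $D(\ba_1,\dots,\ba_m)$ be the $\bZ^{\ba_1\Delta\cdots\Delta\ba_m,\emptyset}$-weight of the event that each pair is connected and that distinct pairs lie in distinct clusters. By \eqref{eq:switch}, any of the pairs may be moved to the second current, so this agrees with \eqref{eq:D} when $m=2$. Put $\hat D=D/\prod_i\cor{\ba_i}$ and $\iota_{ij}=1-\hat D(\ba_i,\ba_j)$.

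\paragraph{Step 1: a union bound.}
We claim that
\begin{equation}\label{eq:union}
\hat D(\ba_1,\dots,\ba_4)\ge1-\sum_{i<j}\iota_{ij}.
\end{equation}
Let $\bb$ be a list of one or two pairs. Let $\pi$ be the measure of mass $\hat D(\bb)$ that the above event induces on the union $T$ of their clusters. For $i=1,2$, let $X_i\in[0,1]$ be the factor by which removing $T$ reduces $\cor{\ba_i}$. Then $\pi[X_i]=\hat D(\ba_i,\bb)$.

The quantity $\pi[X_1X_2]$ is the normalised weight of the configurations in which $\ba_1$ and $\ba_2$ are added to the first and second current, outside $T$. Those in which $\ba_1$ and $\ba_2$ lie in distinct clusters contribute $\hat D(\ba_1,\ba_2,\bb)$. The others contribute at most $\iota_{12}$, as one sees by conditioning on the common cluster and applying Griffiths' inequality to the pairs of $\bb$. Since $X_1X_2\ge X_1+X_2-1$,
\[
\hat D(\ba_1,\ba_2,\bb)\ge\hat D(\ba_1,\bb)+\hat D(\ba_2,\bb)-\hat D(\bb)-\iota_{12}.
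\]
With one pair in $\bb$, this is the analogue of \eqref{eq:union} for three pairs. With $\bb=(\ba_3,\ba_4)$ and $\hat D(\bb)=1-\iota_{34}$, it then gives \eqref{eq:union}.

\paragraph{Step 2: joining four clusters.}
Fix $r$ with $u_1,\dots,u_4\in\Lambda_r$, and fix distinct points $x_1,\dots,x_4$. Let $u$ be such that the box $B=u+\Lambda_r$ contains no $x_i$, and put $a_i=u+u_i$. Let $\mathcal J_u$ be the event that all edges of $B$ are open, that every $x_i$ is connected to $B$, and that the $x_i$ lie in four distinct clusters once the edges of $B$ are removed.

Take a configuration counted by $D(\ba_1,\dots,\ba_4)$, with sources $(\ba_1\Delta\ba_2,\ba_3\Delta\ba_4)$, and keep it outside $B$. Inside $B$, flip the parity of $\n_1$ along a fixed path from $a_1$ to $a_2$, and that of $\n_2$ along a fixed path from $a_3$ to $a_4$. Allow all values with the new parities and with $\n_1>0$. The resulting configurations have sources $(x_1x_2,x_3x_4)$ and lie in $\mathcal J_u$. The map on outside configurations and inside parities is injective, and the total inside weights for given parities are comparable up to a factor depending on $r$. Hence
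\[
\bZ^{x_1x_2,\,x_3x_4}[\mathcal J_u]\ge c_rD(\ba_1,\dots,\ba_4).
\]

If the boxes $B,B'$ around $u,u'$ are disjoint, then $\mathcal J_u$ and $\mathcal J_{u'}$ cannot both occur. Indeed, the open box $B'$ would meet at most one of the four clusters obtained by removing the edges of $B$. The other three points would then be connected through $B$ without using $B'$. So at most $|\Lambda_{2r}|$ of the events $\mathcal J_u$ occur. Each implies $x_1\lr x_3$, an event of weight $\frac12|U_4|$. With \eqref{eq:union}, this gives
\begin{equation}\label{eq:U4low}
|U_4(x_1,\dots,x_4)|\ge c_r\sum_u\Big(1-\sum_{i<j}\iota_{ij}\Big)\prod_{i=1}^4\cor{\ba_i},
\end{equation}
where $u$ ranges over any finite set of admissible centres. This inequality involves only spin correlations, so it also holds in infinite volume.

\paragraph{Step 3: summation.}
Sum \eqref{eq:U4low} over the points in the definition of $V_L(R)$, using the admissible $u\in\Lambda_R$ such that $x_i\in a_i+\Lambda_R$ for all $i$. For fixed $u$, the sum of the summand over all $x_i\in a_i+\Lambda_R$ equals $\chi_R^4\big(1-\sum_{i<j}I_R(u_i,u_j)\big)$. The excluded terms, in which some $x_i\in B$ or some $|x_i-x_j|\le L$, contribute at most $C_{r,L}\chi_R^3$. By (i), and since $\chi_R\to\infty$, we get $V_L(R)\ge\frac14c_r|\Lambda_R|\chi_R^4$ for large $R$.\qed

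\section{Proof of the reflected Simon inequality}\label{sec:reflection}

We now prove Proposition \ref{prop:reflect}. Let $G$ be an $N$-network and $y\notin\Lambda_N$, with $f(0)>0$ (otherwise there is nothing to prove). Put $x=\e_1$, and let $\theta$ be the reflection in the hyperplane $\mathbb H=\{z_1=0\}$. We use scales $k<\ell<m<M<N$. The network is symmetric only inside $\Lambda_N$, so we first localise connections.

Let $\mathcal U$ be the event that any two vertices of $\Lambda_\ell$ that are connected in $\n$ are connected using only edges of $E_M$.

\begin{Lem}\label{lem:U}
One has $\mathbf P^{xy}_G[\mathcal U^c]\le\vartheta(\ell,m)+C_m\vartheta(\ell,M)$.
\end{Lem}

\begin{proof}
Let $\mathcal B_1$ be the event that the backbone returns to $\Lambda_m$ after hitting $\partial\Lambda_M$. Stop it at its first return, at a vertex $v$. By \eqref{eq:chain} and \eqref{eq:theta},
\[
\bZ^{xy}[\mathcal B_1]\le\sum_{v\in\partial\Lambda_m}\bZ^{xv}[x\lr\partial\Lambda_M]\,f(v)\le C_m\vartheta(\ell,M)f(x).
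\]
Let $\mathcal B_2$ be the event that open edges not examined by the backbone connect $\Lambda_\ell$ to $\partial\Lambda_m$. Given the backbone, these edges carry a sourceless current, so $\mathbf P^{xy}[\mathcal B_2]\le\vartheta(\ell,m)$.

Suppose that neither event occurs. Then every open path in $\Lambda_m$ from $\Lambda_\ell$ to $\partial\Lambda_m$ uses an examined edge, and so meets the backbone. It meets the part of the backbone before the first visit to $\partial\Lambda_M$. Hence all vertices of $\Lambda_\ell$ whose clusters reach $\partial\Lambda_m$ are connected to each other in $E_M$. The clusters of the remaining vertices of $\Lambda_\ell$ lie in $\Lambda_m$. So $\mathcal U$ occurs.
\end{proof}

\paragraph{Step 1: reflection.}
For $j\le N$, let $\mathcal S_j$ be the event that there is a path in $\Lambda_j$ from $x$ to $\mathbb H$ all of whose edges satisfy $\n_e+\n_{\theta e}>0$. For every vertex $z$ of $G$,
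\begin{equation}\label{eq:fold}
\bZ^{\{x\}\Delta\{z\}}[\mathcal S_j]=\bZ^{\{\theta x\}\Delta\{z\}}[\mathcal S_j].
\end{equation}
This is the switching principle for reflected currents \cite{ADTW,DP}, applied inside $\Lambda_j$. To see it, let $E^+$ be the set of edges of $E_j$ with an endpoint in $\{z_1>0\}$. Fix $\n$ outside $E^+\cup\theta E^+$, and fix $\n_e+\n_{\theta e}$ for $e\in E^+$. The weight then counts the two-colourings of this folded multigraph. Exchange the colours along a fixed simple path from $x$, stopped at its first vertex $u\in\mathbb H$. This is a bijection, and it changes $\partial\n$ by $\{x,u\}\Delta\{\theta x,u\}=\{x,\theta x\}$.

Taking $z=y$ in \eqref{eq:fold} gives
\begin{equation}\label{eq:diff}
f(x)-f(\theta x)\le\bZ^{xy}[\mathcal S_M^c].
\end{equation}

\paragraph{Step 2: a stopping set.}
Let $K$ be the smallest union of clusters of $\n$ that contains $\mathbb H\cap\Lambda_\ell$ and whose intersection with $\Lambda_\ell$ is invariant under $\theta$. We claim that
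\begin{equation}\label{eq:K}
\mathcal S_\ell\subset\{x\in K\},\qquad\{x\in K\}\cap\mathcal U\subset\mathcal S_M .
\end{equation}
For the first inclusion, follow the path backwards from $\mathbb H$: each of its vertices lies in $K$. For the second, note that $x\in K$ means that $x$ is reached from $\mathbb H$ by a chain of points of $\Lambda_\ell$ in which consecutive points are mirror images or are connected in $\n$. On $\mathcal U$, these connections can be made in $E_M$. Folding them onto $\{z_1\ge0\}$ gives $\mathcal S_M$.

For a set $K'$, the event $\{K=K'\}$ depends only on the edges touching $K'$, and it forces $\n=0$ on the edges leaving $K'$. Moreover, if $\partial\n=xz$ and $x\notin K$, then $z\notin K$. Summing over $K'$, we get for every vertex $z$
\begin{equation}\label{eq:markov}
\bZ^{xz}[x\notin K]=\mathbf E^\emptyset_G\big[\cor{\sigma_x\sigma_z}_{G\setminus K}\big].
\end{equation}
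Every path from $x$ to $y$ meets $\partial\Lambda_k$. So \eqref{eq:one} gives Simon's inequality \cite{Sim} in $G\setminus K$, and with Griffiths' inequality,
\[
\cor{\sigma_x\sigma_y}_{G\setminus K}\le\sum_{z\in\partial\Lambda_k}\cor{\sigma_x\sigma_z}_{G\setminus K}\,f(z).
\]
Take expectations and use \eqref{eq:markov} on both sides. Together with \eqref{eq:diff} and \eqref{eq:K}, this yields
\begin{equation}\label{eq:almost}
f(x)-f(\theta x)\le\bZ^{xy}[\mathcal U^c]+\sum_{z\in\partial\Lambda_k}\bZ^{xz}[\mathcal S_\ell^c]\,f(z).
\end{equation}

\paragraph{Step 3: the coefficients.}
Let $z\in\partial\Lambda_k$. If $z_1\le0$, an open path from $x$ to $z$ either reaches $\mathbb H$ inside $\Lambda_\ell$ or reaches $\partial\Lambda_\ell$. By \eqref{eq:theta}, $\bZ^{xz}[\mathcal S_\ell^c]\le\vartheta(1,\ell)$.

If $z_1>0$, the same argument gives $\bZ^{\{\theta x,z\}}[\mathcal S_\ell^c]\le\vartheta(1,\ell)$. Then \eqref{eq:fold} gives
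\[
\bZ^{xz}[\mathcal S^c_\ell]\le\cor{\sigma_x\sigma_z}_G-\cor{\sigma_{\theta x}\sigma_z}_G+\vartheta(1,\ell).
\]
By \eqref{eq:local}, the two correlations converge to $\tau(z-\e_1)$ and $\tau(z+\e_1)$ as $N\to\infty$, uniformly in $G$.

Insert these bounds and Lemma \ref{lem:U} in \eqref{eq:almost}, and recall that $f\le C_kf(0)$ on $\Lambda_k$. Choosing $\ell$, $m$, $M$ and $N$ large, in this order, makes the total error at most $\varepsilon f(0)$.\qed

\begin{thebibliography}{99}\small
\bibitem{Aiz} M. Aizenman. Geometric analysis of $\varphi^4$ fields and Ising models. \emph{Comm. Math. Phys.} 86, 1982.
\bibitem{ABF} M. Aizenman, D. Barsky, R. Fern\'andez. The phase transition in a general class of Ising-type models is sharp. \emph{J. Stat. Phys.} 47, 1987.
\bibitem{ADC} M. Aizenman, H. Duminil-Copin. Marginal triviality of the scaling limits of critical 4D Ising and $\phi^4_4$ models. \emph{Ann. of Math.} 194, 2021.
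\bibitem{ADS} M. Aizenman, H. Duminil-Copin, V. Sidoravicius. Random currents and continuity of Ising model's spontaneous magnetization. \emph{Comm. Math. Phys.} 334, 2015.
\bibitem{ADTW} M. Aizenman, H. Duminil-Copin, V. Tassion, S. Warzel. Emergent planarity in two-dimensional Ising models with finite-range interactions. \emph{Invent. Math.} 216, 2019.
\bibitem{AG} M. Aizenman, R. Graham. On the renormalized coupling constant and the susceptibility in $\varphi^4_4$ field theory and the Ising model in four dimensions. \emph{Nuclear Phys. B} 225, 1983.
\bibitem{BBS} R. Bauerschmidt, D. Brydges, G. Slade. Scaling limits and critical behaviour of the 4-dimensional $n$-component $|\varphi|^4$ spin model. \emph{J. Stat. Phys.} 157, 2014.
\bibitem{CCHS} S. Chatterjee, P. Chinmay, J. Hanson, P. Sosoe. Robust construction of the incipient infinite cluster in high dimensional critical percolation. arXiv:2502.10882.
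\bibitem{DP} H. Duminil-Copin, R. Panis. New lower bounds for the (near) critical Ising and $\varphi^4$ models' two-point functions. \emph{Comm. Math. Phys.} 406, 2025. arXiv:2404.05700.
\bibitem{EGPS} D. van Engelenburg, C. Garban, R. Panis, F. Severo. One-arm exponents of the high-dimensional Ising model. arXiv:2510.23423.
\bibitem{FSS} J. Fr\"ohlich, B. Simon, T. Spencer. Infrared bounds, phase transitions and continuous symmetry breaking. \emph{Comm. Math. Phys.} 50, 1976.
\bibitem{Gri} G. Grimmett. \emph{The Random-Cluster Model}. Springer, 2006.
\bibitem{HHH} M. Heydenreich, R. van der Hofstad, T. Hulshof. High-dimensional incipient infinite clusters revisited. \emph{J. Stat. Phys.} 155, 2014.
\bibitem{HJ} R. van der Hofstad, A. J\'arai. The incipient infinite cluster for high-dimensional unoriented percolation. \emph{J. Stat. Phys.} 114, 2004.
\bibitem{Kes} H. Kesten. The incipient infinite cluster in two-dimensional percolation. \emph{Probab. Theory Related Fields} 73, 1986.
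\bibitem{LW} T. Lupu, W. Werner. A note on Ising random currents, Ising-FK, loop-soups and the Gaussian free field. \emph{Electron. Commun. Probab.} 21, 2016.
\bibitem{MMS} A. Messager, S. Miracle-Sol\'e. Correlation functions and boundary conditions in the Ising ferromagnet. \emph{J. Stat. Phys.} 17, 1977.
\bibitem{Pan} R. Panis. The incipient infinite cluster of the FK-Ising model in dimensions $d\ge3$ and the susceptibility of the high-dimensional Ising model. arXiv:2406.15243.
\bibitem{Pei} Y. R. Pei. Polynomial one-arm decay for the critical Ising model in dimension three. arXiv:2612.12311.
\bibitem{Rao} A. Raoufi. Translation-invariant Gibbs states of the Ising model: general setting. \emph{Ann. Probab.} 48, 2020.
\bibitem{Sim} B. Simon. Correlation inequalities and the decay of correlations in ferromagnets. \emph{Comm. Math. Phys.} 77, 1980.
\end{thebibliography}
\end{document}
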